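# The Bergman projection on domains of finite type: failure of $L^p$ and Hölder regularity, and the loss of derivatives

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Bergman and Szegő projections of the bounded, pseudoconvex, real-analytic domain
$$\{z\in\mathbb C^3:\ |z_3|^2+|z_1^2z_2|^2+(|z_1|^2+|z_2|^2)^4<1\}$$
are unbounded on $L^p$ for every $p\ne2$ and on every Hölder space. We then prove that on every pseudoconvex domain of finite type in $\mathbb C^n$ the Bergman projection loses at most $(n-1)|\frac12-\frac1p|+\varepsilon$ derivatives in $L^p$. For domains defined by sums of squares of holomorphic functions, $n-1$ can be replaced by $n-2$, and this is optimal.

## 1. Introduction

Let $\Omega\subset\mathbb C^n$ be a smoothly bounded pseudoconvex domain, with Bergman projection $P$, Bergman kernel $K$ and boundary distance $\delta$. For $s\ge0$ and $1\le p\le\infty$, let $W^{s,p}$ be the Sobolev(–Slobodeckij) space. For non-integer $s$, $W^{s,\infty}$ is the Hölder space.

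If $\Omega$ has finite D'Angelo type, then $P$ preserves every $W^{s,2}$ [Ca2, KN]. A long-standing problem is whether the same holds for $p\neq2$ and for Hölder spaces; see Question 2 in [KR].

**Previous results.** The answer is yes for strongly pseudoconvex domains [PS]. It is also yes for finite type domains that lie in $\mathbb C^2$ [NRSW], are convex [MS], have locally diagonalizable Levi form [CD], or are $h$-extendible [KR]. Charpentier, Dupain and Mounkaila [CDM] studied the problem for weights $|\rho|^r$, with $\rho$ a special defining function and $r\ge0$ rational. They obtained $L^p$ and Lipschitz estimates on some of these classes, and $L^2$-Sobolev estimates for general finite type.

The known domains with irregular $L^p$ behaviour are not pseudoconvex [Ba], not smooth [Z1], unbounded [KMPS], or of infinite type [BŞ]. Zeytuncu's survey [Z2] leaves open whether, on a smooth pseudoconvex domain, $P$ can be bounded for $p=2$ only. Recently Du [Du] disproved sup-norm estimates for $\bar\partial$ on finite type domains. That theorem does not decide whether $P$ is bounded on $L^p$.

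**New results.** The problem has a negative answer in every dimension $n\ge3$. For integers $k\ge2$ and $m\ge k+2$, put
$$\Omega_{k,m}=\{(z_1,z',z_n)\in\mathbb C\times\mathbb C^{n-2}\times\mathbb C:\ |z_n|^2+|z_1|^{2k}|z'|^2+(|z_1|^2+|z'|^2)^m<1\},$$
$$\gamma=\Big(n-2-\frac1k\Big)\Big(1-\frac{k+1}m\Big)>0 .$$

**Theorem 1.** *The domain $\Omega_{k,m}$ is bounded, pseudoconvex, real-analytic and of finite type. Let $T$ be its Bergman projection, its Szegő projection, or its Bergman projection with weight $|\rho|^r$, for any smooth defining function $\rho$ and any real $r>-1$. Let $s,\sigma\ge0$ and $1\le p\le\infty$. If $\|Tf\|_{W^{s,p}}\le C\|f\|_{W^{s+\sigma,p}}$ for all smooth $f$, then*
$$\sigma\ge\gamma\,\Big|\frac12-\frac1p\Big| .$$
*In particular, $T$ is unbounded on every $W^{s,p}$ with $p\ne2$, including $L^p$ and the Hölder spaces.*

The next theorem gives the estimates that do hold. Call $\Omega$ a *sum-of-squares domain* if it has a defining function $|F|^2-1$, where $F$ is a holomorphic map from a neighbourhood of $\overline\Omega$ to some $\mathbb C^N$. Such domains are pseudoconvex and real-analytic, hence of finite type [DF].

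**Theorem 2.** *Let $\Omega\subset\mathbb C^n$, $n\ge3$, be a smoothly bounded pseudoconvex domain of finite type. Put $\kappa=n-2$ if $\Omega$ is a sum-of-squares domain, and $\kappa=n-1$ otherwise. Then:*

*(a) $\int_\Omega|K(z,w)|\,dV(z)\le C_\varepsilon\,\delta(w)^{-\kappa/2-\varepsilon}$ for every $\varepsilon>0$.*

*(b) $P:W^{s+\sigma,p}\to W^{s,p}$ is bounded whenever $s\ge0$, $1\le p\le\infty$ and $\sigma>\kappa|\frac12-\frac1p|$.*

*(c) $P:L^\infty\to L^q$ is bounded for $1\le q<2+2/\kappa$.*

*For the class of sum-of-squares domains, $n-2$ cannot be lowered in (a), in (c), or in (b) for any $s$ and any $p\ne2$.*

For the class of all finite type domains, the best constant $\kappa$ therefore lies in $[n-2,n-1]$. I do not determine it, and I do not treat the endpoint cases.

Finite type is used only through two known facts.

* **(F1)** $P$ is bounded on $W^{N,2}$ for every $N$ [Ca2, KN].
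* **(F2)** For each $0<\eta<1$ there is a smooth defining function $\rho$ such that $-|\rho|^\eta$ is plurisubharmonic (psh) on $\Omega$. This holds because finite type implies property (P) [Ca1], which implies that the Diederich–Fornæss index is one [Si].

## 2. Proof of Theorem 1

Testing $P$ on single monomials is a standard device on singular Reinhardt domains; see [Z1, Z2]. Our domain is an asymmetric variant of Herbort's example [He]. The asymmetry produces a monomial that has essentially full $L^2$ mass on each of two boxes of very different volumes.

Put
$$d=n-2,\qquad \varphi=|z_1|^{2k}|z'|^2+(|z_1|^2+|z'|^2)^m,\qquad \rho_0=|z_n|^2+\varphi-1.$$
The function $\rho_0+1$ is a sum of squared moduli of monomials, and its radial derivative is positive off the origin. So $\Omega_{k,m}$ is a complete Reinhardt sum-of-squares domain.

We first treat the weighted Bergman projection, which includes the case $r=0$. Let $\omega_0=|\rho_0|^r$, and let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\omega_0)$. The given weight is $u\omega_0$, with $u$ smooth and positive on the closure. For a large integer $N$ put
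$$t=1/N,\qquad h=z_1^{kd-1}z_n^N,\qquad e=h/\|h\|.$$
Constants below do not depend on $N$.

**The norm of $h$.** Integrate in $z_n$, and then use $1-\varphi\le\exp(-|z_1|^{2k}|z'|^2)$ to integrate in $z'$. This gives
$$\begin{aligned}\|h\|^2&=\pi B(N+1,r+1)\int_{\varphi<1}|z_1|^{2kd-2}(1-\varphi)^{N+r+1}\\&\lesssim t^{r+1}\int_{|z_1|<1}\frac{\min(|z_1|^{2kd},t^d)}{|z_1|^2}\ \lesssim\ t^{r+1+d}\log N .\end{aligned}\tag{2.1}$$

**Two boxes.** Put
$$(a_1,b_1)=\big(t^{\frac{m-1}{2km}},\,t^{\frac1{2m}}\big),\qquad (a_2,b_2)=\big(t^{\frac1{2m}},\,t^{\frac{m-k}{2m}}\big).$$
Then $a_i^kb_i=t^{1/2}$ and $t\le a_i,b_i\le t^{1/(2m)}$. With $L=2^m+2$, define
$$E_i=\{a_i/2<|z_1|<a_i,\quad |z'|<b_i,\quad Lt<1-|z_n|^2<2Lt\}.$$
On $E_i$ we have $t<-\rho_0<2Lt$ and $|h|\asymp a_i^{kd-1}$. Also $|E_i|\asymp ta_i^2b_i^{2d}=t^{1+d}a_i^{2-2kd}$. Hence
$$|h|^2\asymp t^{1+d}/|E_i|\ \text{ on }E_i,\qquad |E_1|/|E_2|\asymp(a_2/a_1)^{2kd-2}=N^\gamma.\tag{2.2}$$

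Let $\chi_i\in C_c^\infty(E_i)$ be a fixed nonzero, nonnegative bump function of the variables $\big(|z_1|/a_i,\ |z'|^2/b_i^2,\ (1-|z_n|^2)/t\big)$. Put $f_i=t^{-(r+1+d)/2}\chi_ih$.

The monomials form an orthogonal basis of $A^2(\omega_0)$, and $f_i$ is orthogonal to all of them except $h$. By (2.1) and (2.2),
$$\langle f_i,g\rangle=c_i\langle e,g\rangle\quad\text{for all }g\in A^2(\omega_0),\qquad c_i=\langle f_i,e\rangle\gtrsim(\log N)^{-1/2}.$$

**The projection couples the boxes.** Let $g_i=T(f_i/u)$. Then $\langle ug_i,g\rangle=c_i\langle e,g\rangle$ for all $g\in A^2(\omega_0)$. Taking $g=e$ gives $\|g_i\|\gtrsim c_i$. Taking $g=g_i$ then gives $\langle e,g_i\rangle\gtrsim c_i$. Therefore
$$\langle T(f_i/u),f_j\rangle=c_j\langle g_i,e\rangle\gtrsim1/\log N\qquad(i,j\in\{1,2\}).\tag{2.3}$$

**Conclusion.** We have $|f_i|\lesssim t^{-r/2}|E_i|^{-1/2}$, and each derivative costs at most a factor $CN$. Moreover, $\omega_0f_j$ is an eigenfunction of $\partial/\partial\arg z_n$ with eigenvalue $\sqrt{-1}\,N$, so we may integrate by parts in $\arg z_n$. For integer $s$, and then by interpolation for all $s\ge0$, we obtain
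$$\begin{aligned}\|f_i/u\|_{W^{s,p}}&\lesssim N^st^{-r/2}|E_i|^{\frac1p-\frac12},\\ |\langle g,f_j\rangle|&\lesssim N^{-s}t^{r/2}|E_j|^{\frac12-\frac1p}\|g\|_{W^{s,p}}.\end{aligned}\tag{2.4}$$
The assumed estimate for $T$, together with (2.3), now yields
$$1/\log N\lesssim N^\sigma(|E_j|/|E_i|)^{\frac12-\frac1p}.$$
Take $(i,j)=(1,2)$ if $p\ge2$, and $(i,j)=(2,1)$ if $p<2$. By (2.2), $\sigma\ge\gamma|\frac12-\frac1p|$.

**The Szegő projection.** Replace $\omega_0\,dV$ by the boundary measure $d(\arg z_n)\,dV(z_1,z')$. Surface measure is a smooth positive multiple of it, and the monomials form an orthogonal basis of the Hardy space. As in (2.1), $\|h\|^2\lesssim t^d\log N$.

Let $E_i$ be the part of the boundary where $a_i/2<|z_1|<a_i$ and $|z'|<b_i$. Put $f_i=t^{-d/2}\chi_i(z_1,z')h$. Then $|h|^2\asymp t^d/|E_i|$ on $E_i$, and $|E_1|/|E_2|\asymp N^\gamma$. So (2.3) holds, and (2.4) holds without the factors $t^{\pm r/2}$. The conclusion follows as before. ∎

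**Remarks.**

1. Since $\delta\asymp t$ on both boxes, the same proof gives unboundedness on the weighted spaces $L^p_s(\delta^\beta)$, $p\ne2$, considered in [CDM].

2. For every $p>2$, Kohn's canonical solution operator for $\bar\partial$ is unbounded on $L^p$ on some $\Omega_{k,m}\subset\mathbb C^3$. To see this, take $r=0$ and $f=t^{-(1+d)/2}\chi_1(z_1,z')h$, with no cutoff in $z_n$. Then
$$\|f\|_p+\|\bar\partial f\|_p\lesssim N^{1/(2k)}|E_1|^{\frac1p-\frac12},\qquad \|Pf\|_p\gtrsim|E_2|^{\frac1p-\frac12}/\log N.$$
So $\|f-Pf\|_p/\|\bar\partial f\|_p\to\infty$ once $\gamma(\frac12-\frac1p)>\frac1{2k}$.

## 3. A geometric dichotomy

Write $\mathcal Lg$ for the complex Hessian of $g$, $|\partial g|^2$ for the Hermitian form $X\mapsto|\partial g(X)|^2$, $\beta$ for the Euclidean form, and $\mathbb D^n$ for the unit polydisc.

Roughly, the next proposition says that a point at depth $t$ satisfies one of two alternatives. Either it is the centre of an embedded polydisc of volume about $t^n$, or there is a weight that localizes to a small ball around it.

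**Proposition 3.** *Let $\Omega\subset\mathbb C^n$, $n\ge3$, be smoothly bounded and pseudoconvex. Let $\rho$ be a smooth defining function with*
$$H:=\mathcal L(-\log|\rho|)\ge\tfrac12|\partial\rho|^2/\rho^2\quad\text{on }\Omega.$$
*Fix $\varepsilon,a\in(0,\frac12)$. Let $w\in\Omega$ with $t=\delta(w)$ sufficiently small, and let $\zeta$ be the nearest boundary point. Then there are a number $R>0$ with $t\lesssim R^2\le1$, a smooth real function $\Theta$, and a holomorphic embedding $q:2\mathbb D^n\to\Omega$ with constant Jacobian determinant and $q(0)=w$, such that:*

*(i) The set $Q=q(\mathbb D^n)$ has volume $|Q|\gtrsim t^nR^2$, and on $Q$ we have $\delta\asymp t$ and $\Theta\lesssim1$.*

*(ii) $e^{\Theta(z)}\gtrsim t^{2\varepsilon}|z-\zeta|^2/R^2$ on $\Omega$.*

*(iii) $\mathcal L\Theta+aH\ge a^{-1}|\partial\Theta|^2$ on $\{z\in\Omega:|\rho|<t^{1+\varepsilon}e^\Theta\}$.*

*The implied constants do not depend on $w$.*

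*Proof.* Extend $\rho$ smoothly to $\mathbb C^n$, positive outside $\overline\Omega$. Decompose a vector $X$ into complex tangential and normal parts at the nearest boundary point. Pseudoconvexity then gives, on bounded sets,
$$\mathcal L\rho(X)\ge-C|X|\big(|\rho||X|+|\partial\rho(X)|\big).$$
Consequently, if $\Psi$ is a holomorphic map into a fixed bounded set with $|d\Psi|\le\varrho\lesssim1$, and $g$ is any positive multiple of $\rho\circ\Psi$, then
$$\mathcal Lg\ge-C\varrho\,(|g|+|dg|)\,\beta.\tag{3.1}$$

Fix an integer $M\ge2/\varepsilon$. A monomial is called *pure* if it is holomorphic or antiholomorphic. All coordinate changes below are polynomial automorphisms of $\mathbb C^n$ with constant Jacobian determinant.

**Step 1: rescaling by the second Levi eigenvalue.** Multiplying $\rho$ by a constant comparable to 1, assume $|\nabla\rho(\zeta)|=1$. Make an affine change of coordinates, followed by the usual shear $v\mapsto v+(\text{polynomial in }u)$ that removes pure terms. This gives coordinates $(u,v)\in\mathbb C^{n-1}\times\mathbb C$ in which $\zeta=0$, $w=(0,-t)$ and
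$$\rho=\operatorname{Re}v+\varphi(u)+\operatorname{Re}\big(v\,e(u,v)\big),\qquad e(0)=0.\tag{3.2}$$
Here $\varphi$ has no pure terms of degree $\le M$, and
$$\varphi=\sum\lambda_j|u_j|^2+O(|u|^3),\qquad0\le\lambda_1\le\dots\le\lambda_{n-1}\le1.$$
The coordinate change, its inverse, $\varphi$ and $e$ are *uniformly smooth*: each derivative is bounded on bounded sets, independently of $w$.

Put
$$\mu=\max(\lambda_2,t^{1/2}),\qquad u_j=\frac{\mu\,\xi_j}{\max(\lambda_j,\mu)^{1/2}},\qquad\varphi_1(\xi)=\mu^{-2}\varphi(u).$$
The dilation factors lie in $[\mu,\mu^{1/2}]$, and the first two equal $\mu^{1/2}$. So the real Jacobian of $\xi\mapsto u$ is at least $\mu^{2(n-2)}$.

We claim that $\varphi_1$ is uniformly smooth. This is clear for its quadratic part and for its Taylor remainder of order four. Let $C_3$ be its cubic part. The form $\mathcal LC_3$ is odd in $\xi$, and its norm is comparable to $\|C_3\|$ because $C_3$ has no pure terms. So (3.1) gives $\|C_3\|\lesssim1+\mu^{1/2}\|C_3\|$. This bounds $C_3$ when $\mu$ is small, and the bound is trivial otherwise.

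Suppose $\mu=t^{1/2}$. Take $R=1$, $\Theta=0$ and $Q=\{|\xi_j|<c,\ |v+t|<ct\}$, with $c$ a small constant. By (3.2), $|\rho+t|<t/2$ on the doubled polydisc. Also $|Q|\gtrsim t^n$, so the proposition holds in this case. From now on assume $\mu=\lambda_2>t^{1/2}$.

**Step 2: a normal form.** We follow the normalization used for Levi corank one; compare [Ch]. Write $\xi=(x,y)\in\mathbb C\times\mathbb C^{n-2}$. The quadratic part of $\varphi_1$ is $(\lambda_1/\mu)|x|^2+|y|^2$.

Successive substitutions $y_j\mapsto y_j-c_{jl}x^l$, for $l=2,\dots,M-1$, remove the terms $x^l\bar y_j$ and their conjugates. They have bounded coefficients and create no pure terms of degree $\le M$. Thus
$$\varphi_1=A(x)+2\operatorname{Re}\big(y\cdot B(x)\big)+|y|^2+E .$$
Here $A$ and the components of $B$ are polynomials in $x,\bar x$, of degree at most $M$ and $M-1$ respectively, with no harmonic monomials. The remainder $E$ is a sum of uniformly smooth functions times monomials whose degrees in $(x,\bar x)$ and $(y,\bar y)$ are $(M+1,0)$, $(M,1)$, $(1,2)$ or $(0,3)$.

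For $A=\sum A_{jl}x^j\bar x^l$ put $\|A\|_r=\sum|A_{jl}|r^{j+l}$, and define $\|B\|_r$ likewise. For $0<r\le1$ put
$$\tau(r)=\|A\|_r+r^M,\qquad D(r)=\mu^2\tau(r).$$
The function $\tau(r)/r^2$ is bounded and nondecreasing. We claim that for small $r$,
$$\|B\|_r\lesssim r^{1/4}\tau(r)^{1/2}.\tag{3.3}$$

Fix $y$ with $|y|=y_0:=r^{-1/4}\tau^{1/2}$, so that $y_0\lesssim r^{3/4}$. In $C^2(|X|\le1)$,
$$\varphi_1(rX,y)=y_0^2+2\operatorname{Re}\big(y\cdot B(rX)\big)+O(\tau).$$
Since $B$ has no harmonic monomials, we can choose $X$ and $y$ so that the $X$-Laplacian of the middle term is at most $-cy_0\|B\|_r$. Then (3.1), with $\varrho\asymp r$, gives
$$y_0\|B\|_r\lesssim\tau+r\big(y_0^2+y_0\|B\|_r\big).$$
Since $ry_0^2\le\tau$, (3.3) follows.

**Step 3: the polydisc.** If $D(t^\varepsilon)\le t$, put $R=t^\varepsilon$. Otherwise define $R<t^\varepsilon$ by $D(R)=t$. In both cases $R^2\gtrsim t$ and $\tau(R)\le t/\mu^2\le1$. Let
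$$Q=\{|x|<cR,\quad|y_j|<ct^{1/2}/\mu,\quad|v+t|<ct\}.$$
On the doubled polydisc, (3.3) gives $\mu^2|\varphi_1|\lesssim ct$. Hence $|\rho+t|<t/2$ there when $c$ is small. Also
$$|Q|\gtrsim\mu^{2(n-2)}R^2(t/\mu^2)^{n-2}t^2=t^nR^2.$$
If $R=t^\varepsilon$, we finish by taking $\Theta=0$. So assume that $R<t^\varepsilon$ and $D(R)=t$.

**Step 4: a cutoff at one scale.** For $R\le r\le t^\varepsilon$, define a chart $\Phi_r(X,Y,Z)$ by
$$x=rX,\qquad y=\tau(r)^{1/2}Y,\qquad v=D(r)Z.$$
Let $\hat\beta$ be the Euclidean form of this chart. On $4\mathbb D^n$ we have $|d\Phi_r|\lesssim r$ and $\hat\beta\lesssim t^{-2}\beta$. By (3.2) and (3.3),
$$\hat\rho:=\frac{\rho\circ\Phi_r}{D(r)}=\operatorname{Re}Z+A_r(X)+|Y|^2+O(t^{\varepsilon/4})\quad\text{in }C^2(4\mathbb D^n),\tag{3.4}$$
where $A_r(X)=A(rX)/\tau(r)$.

Since $\tau(r)\ge t$ and $r^M\le t^2$, the polynomial $\lambda=\partial_X\partial_{\bar X}A_r$ has norm comparable to 1. By (3.1) and (3.4), $\lambda\ge-Ct^{\varepsilon/4}$ for $|X|\le3$.

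Choose a smooth function $0\le b(X)\le1$ that equals 1 on $\{|X|\le3,\ |\lambda|\le t^{\varepsilon/8}\}$ and is supported in $\{|X|<4,\ |\lambda|<2t^{\varepsilon/8}\}$. By the Remez sublevel set estimate for polynomials of degree $\le M$, its support has area $\lesssim\alpha^4$, where
$$\alpha=t^{\varepsilon/(32M)}.$$
The logarithmic potential $\phi=\frac2\pi\log|\cdot|*b$ therefore satisfies
$$\mathcal L\phi=b\,|dX|^2,\qquad \|\phi\|_{C^1(|X|\le4)}\lesssim\alpha^2.$$

Let $U_r$ be the part of $3\mathbb D^n$ where $0<-\hat\rho\le C_0t^\varepsilon$, for a fixed large constant $C_0$. We have $\mathcal L\hat\rho\le|\hat\rho|H$ and $|\partial\hat\rho|^2\le2\hat\rho^2H$. So on $U_r$, (3.4) gives
$$\lambda|dX|^2+|dY|^2\le Ct^\varepsilon H+Ct^{\varepsilon/4}\hat\beta,$$
$$|dZ|^2\lesssim t^\varepsilon H+|dX|^2+|dY|^2+t^{\varepsilon/2}\hat\beta .$$
It follows that $\hat\beta\lesssim|dX|^2+t^\varepsilon H$. At points where $b\neq1$ we have $\lambda\ge t^{\varepsilon/8}$, and the first inequality then gives $|dX|^2\lesssim t^{\varepsilon/2}H$. Hence
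$$c\hat\beta\le\mathcal L\phi+t^{\varepsilon/2}H\quad\text{on }U_r.\tag{3.5}$$

Fix two cutoffs with values in $[0,1]$: a function $\chi\in C_c^\infty(2\mathbb D^n)$ equal to 1 on $\mathbb D^n$, and a function $\chi_1\in C_c^\infty(3\mathbb D^n)$ equal to 1 on $2\mathbb D^n$. Fix an integer $L$, depending only on $\varepsilon$ and $M$, such that $\alpha^{L-1}\le t^3$. Put
$$\theta_r=1-\chi+\alpha^{-1}\chi_1^L\phi .$$
Then $\theta_r=1-\chi+O(\alpha)$ and $|\partial\theta_r|^2\lesssim\chi_1^L\hat\beta$. By (3.5), for small $t$ we have on $U_r$
$$\begin{aligned}\mathcal L\theta_r+\alpha^{-1}t^{\varepsilon/2}H&\ge\big(c\alpha^{-1}\chi_1^L-C\chi_1^L-C\alpha\chi_1^{L-2}\big)\hat\beta\\&\ge\big(\tfrac c2\alpha^{-1}\chi_1^L-C'\alpha^{L-1}\big)\hat\beta.\end{aligned}$$
For the last inequality, distinguish whether or not $\chi_1$ exceeds a large multiple of $\alpha$. Since $t^{\varepsilon/2}\le\alpha^2$, we conclude that
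$$\mathcal L\theta_r+\alpha H+Ct\beta\ge c\,\alpha^{-1}|\partial\theta_r|^2\quad\text{on }U_r.\tag{3.6}$$
This also holds at points of $\Omega$ outside $\Phi_r(3\mathbb D^n)$, where $\theta_r$ is locally equal to 1.

**Step 5: summing the scales.** Let $r_j=4^jR$, and let $J$ be the largest index with $r_J\le t^\varepsilon$. Then $J\lesssim\log(1/t)$, so $\alpha':=(J+1)\alpha\to0$ as $t\to0$. Define
$$\Theta=(\log16)\sum_{j=0}^J\theta_{r_j}+\alpha|z|^2.$$

Since $\tau(4r)\ge16\tau(r)$, we have $\Phi_r(3\mathbb D^n)\subset\Phi_{4r}(\mathbb D^n)$. Therefore
$$e^\Theta\lesssim16^j\le D(r_j)/t\quad\text{on }\Phi_{r_j}(3\mathbb D^n).\tag{3.7}$$
As $Q\subset\Phi_R(2\mathbb D^n)$, this completes (i).

If $|z-\zeta|>Cr_j$, then $z\notin\Phi_{r_i}(2\mathbb D^n)$ for $i\le j$, so $e^{\Theta(z)}\gtrsim16^j$. Together with $e^\Theta\gtrsim1$, this gives $e^\Theta\gtrsim\min(|z-\zeta|,t^\varepsilon)^2/R^2$, which implies (ii).

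Finally, let $z$ lie in the set in (iii). By (3.7), if $z\in\Phi_{r_j}(3\mathbb D^n)$ then $z\in\Phi_{r_j}(U_{r_j})$. So (3.6) holds at $z$ for every $j$. Summing and applying Cauchy–Schwarz,
$$\mathcal L\Theta+C\alpha'H\ge c\alpha^{-1}\sum_j|\partial\theta_{r_j}|^2+\tfrac\alpha2\beta\gtrsim|\partial\Theta|^2/\alpha'.$$
This gives (iii) for small $t$. ∎

## 4. The kernel on a boundary layer

The following estimate is due to Berndtsson and Charpentier [BC]. We include a short proof.

**Lemma 4.** *Let $V>0$ be bounded and continuous on a bounded pseudoconvex domain $\Omega$, with $-V$ psh. For $0<\nu<1$ and $f\in L^2$,*
$$\int|Pf|^2V^\nu\le(1-\sqrt\nu)^{-2}\int|f|^2V^\nu.$$

*Proof.* Suppose first that $V$ is smooth and positive on $\overline\Omega$. Put $\psi=-\nu\log V$, so that $|\partial\psi|^2\le\nu\mathcal L\psi$. Let $h=Pf$ and $I^2=\int|h|^2e^\psi$.

Decompose $he^\psi=g+u$ in $L^2(e^{-\psi})$, with $g$ holomorphic and $u$ orthogonal to the holomorphic functions. Since $\bar\partial u=he^\psi\bar\partial\psi$, Hörmander's estimate gives $\int|u|^2e^{-\psi}\le\nu I^2$. Thus
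$$I^2=\int f\bar g+\int h\bar u\le I\Big(\int|f|^2e^\psi\Big)^{1/2}+\sqrt\nu\,I^2.$$
So $P$ has norm at most $(1-\sqrt\nu)^{-1}$ on $L^2(V^{-\nu})$, and by duality on $L^2(V^\nu)$.

In general, exhaust $\Omega$ by pseudoconvex domains $\Omega_j\Subset\Omega$ and use mollifications $V_j\le V$. By weak compactness, $P_{\Omega_j}f\to Pf$ pointwise. Fatou's lemma finishes the proof. ∎

**Proposition 5.** *In the setting of Theorem 2, for every $\varepsilon>0$, $w\in\Omega$ and $t_1\ge t:=\delta(w)$,*
$$\int_{\delta(z)<t_1}|K(z,w)|\,dV(z)\le C_\varepsilon\,\frac{t_1}t\,t^{-\kappa/2-\varepsilon}.$$

*Proof.* We may assume that $\varepsilon$ is small. We may also assume that $t$ is small, since otherwise Cauchy–Schwarz suffices. Choose $\frac34<\nu<\eta<1$ with $20(1-\nu^2)\le\varepsilon$. Define $\rho$ and a holomorphic function $\ell$ as follows.

* In the general case, take $\rho$ from (F2) and put $\ell\equiv t$.
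* In the sum-of-squares case, put $\rho=|F|^2-1$ and $\ell(z)=1-\langle F(z),F(w)\rangle$. Then
$$2\operatorname{Re}\ell=|F-F(w)|^2+|\rho|+|\rho(w)|\quad\text{on }\Omega.\tag{4.1}$$

In both cases $\operatorname{Re}\ell\gtrsim t$ and $\ell(w)\asymp t$, and the hypothesis of Proposition 3 holds. Moreover, $G=\log(|\ell|/|\rho|)$ satisfies
$$\mathcal LG=H\ge\eta|\partial G|^2.\tag{4.2}$$
In the first case this is (F2). In the second case, $\rho$ is psh. So is $\rho/|\ell|^2$, because it is a positive multiple of $|\Psi\circ F|^2-1$, where $\Psi$ is an automorphism of the ball sending $F(w)$ to 0. Hence $H\ge|\partial G_i|^2$ for $G_0=-\log|\rho|$ and $G_1=\log(|\ell|^2/|\rho|)$. Since $G=(G_0+G_1)/2$, (4.2) follows.

**The weight.** Apply Proposition 3 with $a$ so small that $\frac1{(1-a)\eta}+a\le\frac1\nu$. On the set in (iii),
$$\mathcal L(G+\Theta)\ge(1-a)\eta|\partial G|^2+a^{-1}|\partial\Theta|^2\ge\nu|\partial(G+\Theta)|^2.$$
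So $-e^{-\nu(G+\Theta)}$ is psh there. Put
$$V=\min\Big\{\operatorname{Re}\big((t/\ell)^\nu\big),\ \ 2t^{-\varepsilon\nu}e^{-\nu(G+\Theta)}\Big\}.$$
The first entry is pluriharmonic, and it is strictly the smaller one outside the set in (iii). Hence $-V$ is psh on $\Omega$. Also $V\asymp W^\nu$, where
$$W=\frac t{|\ell|}\min\Big(1,\frac{|\rho|}{t^{1+\varepsilon}e^\Theta}\Big).$$
The function $\ell\circ q$ maps $2\mathbb D^n$ to the right half-plane, so the Schwarz lemma gives $|\ell|\lesssim t$ on $Q$. With (i), this shows that $W\gtrsim1$ on $Q$.

**The estimate.** Let $|f|\le1$ be supported in $\{\delta<t_1\}$. The mean value inequality on $Q$ and Lemma 4 give
$$|Pf(w)|^2\le\frac1{|Q|}\int_Q|Pf|^2\lesssim t^{-n}R^{-2}\int_{\delta<t_1}W^{\nu^2}.$$
By separating the cases $W\ge t^{20}$ and $W<t^{20}$, we get $W^{\nu^2}\le t^{-\varepsilon}W+t^{10}$. Using (ii) and $R^2\gtrsim t$, we obtain
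$$|Pf(w)|^2\lesssim t^{-n-4\varepsilon}\,t_1I+t^{9-n},\qquad I=\int_{\delta<t_1}\frac{dV(z)}{|\ell(z)|\,|z-\zeta|^2}.\tag{4.3}$$

**The integral $I$.** Where $\delta\gtrsim1$, the integrand is $O(1/t)$ in the general case, and $O(1)$ in the sum-of-squares case by (4.1).

Cover a neighbourhood of $\partial\Omega$ by finitely many coordinate boxes $(\rho,\vartheta,x')$, with $x'\in\mathbb R^{2n-2}$, in which $\partial_\vartheta$ is the vector field $i\nabla\rho$. In each box $|z-\zeta|\gtrsim|x'-x_0'|$ for some $x_0'$. The function $|x'-x_0'|^{-2}$ is locally integrable because $n\ge3$. In the general case this gives $I\lesssim t_1/t$.

In the sum-of-squares case, (4.1) gives $d\ell=-\partial\rho+O(|\ell|^{1/2})$. So $|\partial_\vartheta\operatorname{Im}\ell|\gtrsim1$ wherever $|\ell|$ is small. Since $\ell$ is bounded in $C^2$, each $\vartheta$-segment splits into boundedly many intervals, on each of which $|\ell|\gtrsim1$ or $|\partial_\vartheta\operatorname{Im}\ell|\gtrsim1$. As $|\ell|\gtrsim t+|\operatorname{Im}\ell|$, we get $\int d\vartheta/|\ell|\lesssim\log(1/t)$. Hence $I\lesssim t_1\log(1/t)$.

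In both cases (4.3) gives $|Pf(w)|^2\lesssim(t_1/t)^2t^{-\kappa-5\varepsilon}$. Take the supremum over $f$ and rename $\varepsilon$. ∎

## 5. Proof of Theorem 2

After a dilation we may assume $\delta<1$. For $j\ge0$ put
$$S_j=\{2^{-j-1}\le\delta<2^{-j}\},\qquad P_jf=P(1_{S_j}f).$$
We have $K(\cdot,z)=P\phi_z$, where $\phi_z$ is a radial bump of integral 1 and radius $\delta(z)/2$ centred at $z$. So (F1) and the Sobolev embedding theorem give $\|K(\cdot,z)\|_{C^N(\overline\Omega)}\lesssim\delta(z)^{-N-2n-1}$. Consequently,
$$\|P_jf\|_{C^N(\overline\Omega)}\le C_N2^{j(N+2n+1)}\|f\|_{L^1}.\tag{5.1}$$

**Proof of (a).** Let $|f|\le1$ and $d_j=2^{-j(1+\varepsilon)}$. By Proposition 5,
$$|P_jf|\lesssim2^{j(\kappa/2+C\varepsilon)}\quad\text{on }\{\delta\ge d_j\},$$
where $C$ depends only on $n$.

If $\delta(w)<d_j$ and $j$ is large, expand $P_jf$ about the point of depth $2d_j$ on the normal through $w$. By Cauchy's estimates, the Taylor terms of order less than $N$ obey the same bound at $w$. By (5.1), the remainder is $O(d_j^N2^{j(N+2n+1)})$, which is $O(1)$ once $N\varepsilon\ge2n+1$. Bounded values of $j$ are covered by (5.1).

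Since $\varepsilon$ is arbitrary, we conclude that for every $\varepsilon>0$,
$$\sup_{w\in\Omega}\int_{S_j}|K(z,w)|\,dV(z)\lesssim2^{j(\kappa/2+\varepsilon)}.\tag{5.2}$$
Sum (5.2) over $2^{-j}>\delta(w)$, and apply Proposition 5 to the remaining set $\{\delta<\delta(w)\}$. This proves (a).

**Proof of (c).** If $|f|\le1$, then $\|P_jf\|_2\lesssim2^{-j/2}$. With (5.2), this gives for $q\ge2$
$$\|P_jf\|_q\lesssim2^{-j/q}\,2^{j(\kappa/2+\varepsilon)(1-2/q)}.$$
If $q<2+2/\kappa$, this is summable for small $\varepsilon$.

**Proof of (b).** By (a) and (5.2), $P_j$ has norm $\lesssim2^{j(\kappa/2+\varepsilon)}$ on both $L^1$ and $L^\infty$. Its norm on $L^2$ is at most 1. By Riesz–Thorin, its norm on $L^p$ is $\lesssim2^{j(\kappa|1/2-1/p|+\varepsilon)}$.

Combine this with (5.1) and the inequality $\|h\|_{W^{s,p}}\lesssim\|h\|_p^{1-s/N}\|h\|_{W^{N,p}}^{s/N}$, taking $N$ large. We obtain
$$\|P_j\|_{L^p\to W^{s,p}}\lesssim2^{js_1}\qquad\text{for every }s_1>s+\kappa\big|\tfrac12-\tfrac1p\big|.\tag{5.3}$$
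Fix such an $s_1$ with $s_1<s_2:=s+\sigma$, and fix an integer $N>s_2$.

We next use Bell's construction [Be]. Let $Z=\sum Z_l\,\partial/\partial z_l$ be a smooth vector field with $Z\rho=1$ near $\partial\Omega$. For $g\in C^\infty(\overline\Omega)$ and $k\ge0$, the function $\sum_l\partial_{z_l}(Z_l\rho^{k+1}g)$ is orthogonal to $A^2(\Omega)$. Subtracting $\frac1{k+1}$ times this function from $\rho^kg$ leaves $\rho^{k+1}L_kg$, where $L_k$ is a first-order operator with smooth coefficients. Iterating, we find a differential operator $\mathcal D$ of order $N$ such that
$$Pg=P(\rho^N\mathcal Dg).$$

Now let $f\in W^{s_2,p}\cap L^2$, with $W^{s_2,p}$ norm 1. Extend $f$ to $\mathbb C^n$ by Stein's extension operator and take a Littlewood–Paley decomposition. This gives $f=\sum_{j\ge0}f_j$ in $L^2$, with $f_j$ smooth and $\|f_j\|_{W^{k,p}}\lesssim2^{j(k-s_2)}$ for $0\le k\le N$.

Let $\chi_j=\chi(2^j\rho)$, where $\chi\in C_c^\infty(\mathbb R)$ equals 1 near 0. Put
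$$g_j=(1-\chi_j)f_j+\rho^N\mathcal D(\chi_jf_j).$$
Then $Pg_j=Pf_j$, and
$$\|g_j\|_{L^p(S_i)}\lesssim2^{-js_2}\min\big(1,2^{(j-i)N}\big).$$
By (5.3),
$$\|Pf_j\|_{W^{s,p}}\lesssim2^{-js_2}\sum_i2^{is_1}\min\big(1,2^{(j-i)N}\big)\lesssim2^{-j(s_2-s_1)}.$$
Summing over $j$ proves (b). For $p<2$, the operator extends to all of $W^{s_2,p}$ by density.

**Optimality.** The domains $\Omega_{k,m}$ are sum-of-squares domains, and $\gamma\to n-2$ when $m=k^2\to\infty$. So Theorem 1 shows that (b) is optimal.

If (a) held with a smaller $\kappa$, then so would Proposition 5, and hence so would (b). Thus (a) is optimal.

Finally, suppose that $P:L^\infty\to L^q$ is bounded on $\Omega_{k,m}$. Then (2.2)–(2.4), with $r=0$ and $t=1/N$, give
$$N^{\gamma(\frac12-\frac1q)}|E_1|^{1/q}\lesssim\log N.$$
Since $|E_1|\gtrsim N^{-1-1/k-(n-2)/m}$, it follows that
$$\gamma\Big(\frac q2-1\Big)\le1+\frac1k+\frac{n-2}m.$$
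Letting $m=k^2\to\infty$ gives $q\le2+\frac2{n-2}$. Thus (c) is optimal. ∎
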